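\documentclass[11pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\arccosh}{arccosh}
\newcommand{\eps}{\varepsilon}

\title{Infinitely many harmonic spheres from an unstable one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every bumpy metric on $S^3$ carries infinitely many geometrically distinct immersed minimal two-spheres, and infinitely many immersed minimal surfaces of each genus.

This follows from a local theorem, valid in every codimension and without symmetry or curvature assumptions: each neighbourhood of a nondegenerate unstable minimal sphere contains infinitely many others. In particular, on a closed manifold of dimension at least four with finite fundamental group, a generic metric has infinitely many minimal spheres unless all of them are strictly stable.
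\end{abstract}

\maketitle

\section{Introduction}

Sacks and Uhlenbeck \cite{SU} showed that a closed Riemannian manifold with non-contractible universal cover contains a non-constant \emph{harmonic sphere}, that is, a branched minimal immersion of $S^2$. This is the two-dimensional counterpart of the existence of a closed geodesic. For geodesics much more is known: a generic metric on a closed manifold with finite fundamental group has infinitely many \cite{Ra}. It is natural to ask whether the same holds for harmonic spheres.

The variational approach replaces the Dirichlet energy by the $\alpha$-energy or by the Ginzburg--Landau energy. For the target $S^2$, Lamm, Malchiodi and Micallef \cite{LMM} and Gianocca \cite{Gi} proved that the non-constant critical points of lowest energy come from isometries. At higher levels one meets a basic difficulty, whatever the target: new critical points may converge to branched covers, or to bubble trees, of spheres that were already found. We refer to Moore \cite{MoBook} for this Morse-theoretic programme. To our knowledge, the existing multiplicity theorems for general metrics produce only finitely many spheres. For bumpy metrics on $S^3$, Haslhofer and Ketover \cite{HK} found two embedded ones, and Wang and Zhou \cite{WZ} found four. The solutions of Yau's conjecture \cite{IMN,So} give infinitely many minimal hypersurfaces, but do not prescribe their topology.

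There are also rigidity results. Every minimal sphere in the round $S^3$ is an equator \cite{Al}, and there are nearly round ellipsoids with exactly four embedded minimal spheres \cite{Wh91}. We show that for immersed spheres the generic situation is very different.

A minimal immersion $f:\Sigma\to N$ of a closed surface, with normal bundle $\nu$, has a Jacobi operator
\[
L=-\Delta^{\perp}-\mathcal R ,
\]
where $\mathcal R$ is a symmetric endomorphism of $\nu$. We call $f$ \emph{nondegenerate} if $\ker L=0$, and \emph{unstable} if $L$ has a negative eigenvalue. We call $f$ \emph{prime} if some point of its image has exactly one preimage. By unique continuation, a minimal immersion of a connected surface is either prime or a covering of a prime one. Immersions are \emph{geometrically distinct} if their images differ. A metric is \emph{bumpy} if all its closed immersed minimal surfaces are nondegenerate, and this holds generically \cite{Wh17}.

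\begin{theorem}[Infinitely many spheres]\label{thm:main}
For every bumpy metric $g$ on $S^3$ there are infinitely many geometrically distinct prime minimal immersions $S^2\to(S^3,g)$. The same holds with $S^2$ replaced by the closed orientable surface of any genus.
\end{theorem}

Theorem \ref{thm:main} is a consequence of the following local statement.

\begin{theorem}[One unstable surface suffices]\label{thm:local}
Let $f:\Sigma\to(N^n,g)$, $n\ge3$, be a nondegenerate unstable minimal immersion of a closed connected oriented surface of genus $\gamma$. Either fix an integer $h\ge0$, or let $h=m-1$. Put $k=m-h+1$. There is $c>0$ such that, for every sufficiently large integer $m$, there is a minimal immersion $f_m$ of the closed orientable surface of genus $k\gamma+h$ with the following properties:
\begin{enumerate}[label=(\roman*)]
\item its image lies within distance $e^{-cm}$ of $f(\Sigma)$;
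\item $0<k\Area(f)-\Area(f_m)<e^{-cm}$;
\item its second fundamental form satisfies $\max|A|>e^{cm}$;
\item it is prime if $f$ is prime.
\end{enumerate}
\end{theorem}

For $\gamma=h=0$ the $f_m$ are spheres. Let $\mathcal U(N)$ be the set of smooth metrics on $N$ which admit a nondegenerate unstable minimal immersion of $S^2$.

\begin{corollary}\label{cor:generic}
Let $N^n$ be closed, with finite fundamental group and $n\geq3$. The set $\mathcal U(N)$ is open. Every metric in it admits infinitely many geometrically distinct minimal immersions of each closed orientable surface. Moreover:
\begin{enumerate}[label=(\roman*)]
\item If $n=3$, then $\mathcal U(N)$ is dense in the $C^\infty$ topology.
\item If $n\ge4$, then for a $C^\infty$-generic metric $g$, either $g\in\mathcal U(N)$ or all immersed minimal spheres are strictly stable. The set $\mathcal U(N)$ is $C^\infty$-dense among metrics of positive isotropic curvature, and in particular among strictly quarter-pinched metrics.
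\item In all cases $\mathcal U(N)$ is dense in the $C^1$ topology.
\end{enumerate}
\end{corollary}

We have not been able to exclude the second alternative in (ii), and we do not treat degenerate spheres. Nondegeneracy cannot be dropped from Theorem \ref{thm:local}, as the round $S^3$ shows.

The hypotheses are easy to check in examples. In the ellipsoid $\sum_{i=1}^4x_i^2/a_i^2=1$, the sphere $x_4=0$ has $L=-\Delta-a_4^{-2}W$, with $W>0$ independent of $a_4$. Hence, for all but countably many $a_4$, the ellipsoid contains infinitely many immersed minimal spheres, however close it is to being round. The round self-shrinker in $\mathbb R^3$ is minimal for the Gaussian metric, with Jacobi eigenvalues proportional to $l(l+1)-4$, $l\geq0$. Hence there are infinitely many closed immersed self-shrinkers of each genus; for genus zero and one this is due to Drugan and Kleene \cite{DK}.

The proof of Theorem \ref{thm:local} uses bubble trees as a source of new solutions. For $h=0$ we take one central copy of $\Sigma$ and attach $m$ further copies to it, each by a single catenoidal neck. Each outer copy ties the central one to its original position by a weak spring. Together the springs can balance a negative direction of $L$, and this happens when the necks are exponentially small in $m$. The copies are joined along a tree, so no handles are created.

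Joining nearby sheets by catenoids, with the sheets modelled on Green's functions of $L$, is the linearised doubling method of Kapouleas \cite{Ka} and Kapouleas--McGrath \cite{KM}. Locating the necks by extremising a Coulomb-type energy is an idea of Chu and Stern \cite{CS}, whose work is the closest to ours. They double two-sided minimal surfaces of index one in generic three-manifolds, and obtain embedded surfaces of large genus. The case $h=m-1$ of Theorem \ref{thm:local} gives immersed doublings for any positive index and any codimension.

Besides the tree-like configuration, which keeps the genus fixed, the proof has two ingredients. The first is a separation estimate for a system of vector-valued charges (Section \ref{sec:sep}). The second is a finite-rank modification of the area which decouples the sheets (Sections \ref{sec:mod}--\ref{sec:red}). It reduces the problem exactly to finite dimensions, so that no nondegeneracy of the configuration of necks is needed.

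\section{Setting and Proof}

\subsection{Preliminaries}
The following results are used only to deduce Theorem \ref{thm:main} and Corollary \ref{cor:generic} from Theorem \ref{thm:local}.

\begin{theorem}\label{thm:quoted}
Let $N^n$ be a closed manifold.
\begin{enumerate}[label=(\alph*)]
\item \cite{HK} Every bumpy metric on $S^3$ admits an embedded minimal sphere of index one.
\item \cite{Wh17} If a finite group acts on $N$, a generic invariant metric is bumpy.
\item \cite{SU} If the universal cover of $N$ is not contractible, every metric admits a non-constant harmonic sphere.
\item \cite{Mo} If $n\ge4$, then for a generic metric every closed branched minimal surface, orientable or not, is a possibly branched cover of an immersed one.
\item \cite{MM} If $n\ge4$ and the isotropic curvature is positive, every non-constant harmonic sphere is unstable. Strictly quarter-pinched metrics have positive isotropic curvature.
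\end{enumerate}
\end{theorem}

From now on $f$ is as in Theorem \ref{thm:local}. We pull $g$ back by the normal exponential map and work near the zero section $\Sigma\subset\nu$. For $x\in\Sigma$, normal coordinates on $\Sigma$ and radial parallel transport in $\nu$ give coordinates $(z,y)\in T_x\Sigma\times\nu_x$. In these coordinates the metric is Euclidean at the origin and has uniformly bounded derivatives.

Since $\Sigma$ is minimal, the area density of the graph of a section $\xi$ is a smooth function of $(\xi,\nabla\xi)$ of the form
\begin{equation}\label{eq:density}
1+\tfrac12\big(|\nabla\xi|^2-\langle\mathcal R\xi,\xi\rangle\big)+O\big(|\xi|^3+|\xi||\nabla\xi|^2+|\nabla\xi|^4\big).
\end{equation}
Let $G(x,x'):\nu_{x'}\to\nu_x$ be the kernel of $-2\pi L^{-1}$. Near the diagonal it has the standard expansion
\begin{equation}\label{eq:green}
G(x,x')=\log d(x,x')\,P_{xx'}+G_0(x,x'),\qquad|\nabla^jG_0|\le C_j\,d^{\,1-j}\quad(j\ge1),
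\end{equation}
where $P$ is parallel transport. The endomorphism $R(x)=G_0(x,x)$ is symmetric. We also fix a smooth non-increasing function $\eta$, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$.

\subsection{The reduced energy}
We use $k$ copies of $\Sigma$, called \emph{sheets} and numbered $0,\dots,m-h$. For $1\le i\le m$, the $i$-th neck joins sheet $0$ to sheet $\ell(i)=\max\{1,i-h\}$. For $i\ne j$, let $n_{ij}\in\{1,2\}$ be the number of sheets shared by necks $i$ and $j$. In both cases of Theorem \ref{thm:local},
\begin{equation}\label{eq:n}
\#\{l\ne i,j:\ n_{il}\ne n_{jl}\}\le C\qquad\text{with $C$ independent of $m$.}
\end{equation}
A neck is described by a point $x_i\in\Sigma$ and a vector $\tau_i\in\nu_{x_i}$, which gives its axis and its radius. Define
\begin{align}
(\mathsf G\tau)_i&=2R(x_i)\tau_i+\sum_{j\ne i}n_{ij}G(x_i,x_j)\tau_j,\notag\\
\mathcal E(x,\tau)&=\sum_i|\tau_i|^2\Big(1+\log\frac4{|\tau_i|^2}\Big)-\langle\tau,\mathsf G\tau\rangle .\label{eq:E}
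\end{align}
Writing $\tau=tv$ with $|v|^2=\sum|v_i|^2=1$, we have
\begin{equation}\label{eq:Psi}
\mathcal E=t^2\Big(1+\log\frac4{t^2}-\Psi(x,v)\Big),\qquad
\Psi(x,v)=\langle v,\mathsf Gv\rangle+\sum_i|v_i|^2\log|v_i|^2 .
\end{equation}
The function $\Psi$ is unbounded above, because necks with opposite axes attract. We therefore impose a constraint. Let $\delta=m^{-K}$, where the constant $K\ge4$ is chosen in Proposition \ref{prop:sep}.

\begin{definition}
A pair $(x,v)$ is \emph{admissible} if $|v|=1$ and $d(x_i,x_j)\ge\delta$ for $i\ne j$. Let $\Psi_*$ be the maximum of $\Psi$ over admissible pairs, and let $\mathcal K$ be the compact set of admissible pairs with $\Psi\ge\Psi_*-1/m$.
\end{definition}

Instability enters only through the next lemma.

\begin{lemma}\label{lem:size}
There are $c,C>0$, independent of $K$, such that $cm\le\Psi_*\le CKm\log m$ for large $m$.
\end{lemma}

\begin{proof}
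The upper bound follows from $|G(x_i,x_j)|\le CK\log m$. For the lower bound, let $L\varphi=-\mu\varphi$ with $\mu>0$ and $\varphi\neq0$. Then
\[
\iint\langle\varphi(x),G(x,x')\varphi(x')\rangle=\frac{2\pi}\mu\int|\varphi|^2>0 .
\]
Choose the $x_i$ independently and uniformly at random. With probability tending to one they are $\delta$-separated. Since $G\in L^2$, the law of large numbers also gives $\sum_{i\ne j}n_{ij}\langle\varphi(x_i),G(x_i,x_j)\varphi(x_j)\rangle\ge cm^2$ with probability tending to one. Take $v$ proportional to $(\varphi(x_i))_i$. The claim follows from $\sum|\varphi(x_i)|^2\le Cm$ and $\sum|v_i|^2\log|v_i|^2\ge-\log m$.
\end{proof}

\subsection{Separation of the necks}\label{sec:sep}
We show that the constraint is inactive on $\mathcal K$. As in Lieb's separation argument for Coulomb gases (see \cite{RS}), we move one point at a time. Since the charges are vectors, the subharmonic quantity is the squared length of the field.

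\begin{proposition}\label{prop:sep}
One can choose $K$ such that, for large $m$, every $(x,v)\in\mathcal K$ satisfies
\[
|v_i|\ge\frac1{2\sqrt m},\qquad d(x_i,x_j)\ge2\delta\quad(i\ne j).
\]
\end{proposition}

\begin{proof}
The constants $C$ below do not depend on $K$, while the meaning of ``large $m$'' may. Put $V=\max|v_j|\ge m^{-1/2}$, $u_j=v_j/V$ and
\[
F_i(q)=\frac1{\Psi_*}\sum_{j\ne i}n_{ij}G(q,x_j)u_j,\qquad \omega=\frac{\log m}{\Psi_*}\le C\frac{\log m}m .
\]

\emph{Step 1: moving one neck.} For $\delta$-separated $x'$ and arbitrary $v'$, the definition of $\Psi_*$ gives
\[
\langle v',\mathsf G(x')v'\rangle+\sum_j|v_j'|^2\log|v'_j|^2-|v'|^2\log|v'|^2-\Psi_*|v'|^2\le0 .
\]
At $(x,v)$ the left side is at least $-1/m\ge-V^2$. Replace $(x_i,v_i)$ by $(q,Vu)$, where $|u|\le2$ and $d(q,x_j)\ge\delta$ for all $j\ne i$. The logarithmic terms and the term containing $R$ change by at most $CV^2\log m$. Dividing by $\Psi_*V^2$, we get
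\[
2\langle u,F_i(q)\rangle-|u|^2\le2\langle u_i,F_i(x_i)\rangle-|u_i|^2+C\omega .
\]
We optimise in $u$, first for $q=x_i$ and then for general $q$ as above, and obtain
\begin{equation}\label{eq:move}
|F_i(x_i)-u_i|^2\le C\omega,\qquad|F_i(q)|^2\le|F_i(x_i)|^2+C\omega .
\end{equation}

\emph{Step 2: a mean value inequality.} Fix $i$ and use the coordinates centred at $x_i$. Since $2m\delta<m^{-2}$, there is $s\in[m^{-2},2m^{-2}]$ such that $\partial B_s$ has distance at least $\delta$ from every $x_j$. We claim that
\begin{equation}\label{eq:jensen}
\max_{\partial B_s}|F_i|^2-|F_i(x_i)|^2\ge\frac2{\Psi_*}\sum_{j\ne i,\ x_j\in B_s}n_{ij}\big(|u_j|^2-m^{-1/3}\big)\log\frac s{d(x_i,x_j)}-C\omega .
\end{equation}
Let $z_j$ be the coordinate of $x_j$. For $x_j\notin B_{1/m}$, the oscillation of $G(\cdot,x_j)$ on $B_s$ is at most $C/m$. For $x_j\in B_{1/m}$, \eqref{eq:green} gives $G(z,x_j)=\log|z-z_j|\,I+R(x_i)+O(m^{-1}\log m)$ on $B_s$. Thus, for a constant vector $b$, the function
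\[
\bar F(z)=b+\frac1{\Psi_*}\sum_{j\ne i,\ x_j\in B_{1/m}}n_{ij}u_j\log\max\{|z-z_j|,\delta/4\}
\]
satisfies $|\bar F-F_i|\le C\omega$ at all points of $\overline{B_s}$ with $|z-z_j|\ge\delta/4$ for every $j\ne i$.

Let $x_j\in B_s$, $j\neq i$, and let $q$ lie on the circle $\Gamma_j=\{|z-z_j|=\delta/4\}$. By \eqref{eq:n}, $|F_i(q)-F_j(q)|\le CK\omega$. By separation, the $l$-th nearest neighbour of $x_j$ is at distance at least $c\sqrt l\,\delta$ from it. Hence
\[
|F_j(q)-F_j(x_j)|\le\frac Cm\sum_{l\ne j}\frac\delta{d(x_j,x_l)}\le Cm^{-1/2}.
\]
With \eqref{eq:move}, this gives $|\bar F-u_j|\le m^{-1/3}$ on $\Gamma_j$ for large $m$. If $\mu_j$ is the uniform probability measure on $\Gamma_j$, it follows that in $B_s$
\[
\Delta|\bar F|^2\ge2\langle\bar F,\Delta\bar F\rangle\ge\frac{4\pi}{\Psi_*}\sum_{j\ne i,\ x_j\in B_s}n_{ij}\big(|u_j|^2-m^{-1/3}\big)\mu_j .
\]
Integrate against $\frac1{2\pi}\log(s/|z|)$. Since $|F_i|\le2$ at $x_i$ and on $\partial B_s$ by \eqref{eq:move}, we obtain \eqref{eq:jensen}.

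\emph{Step 3: conclusion.} First choose $i$ with $|u_i|=1$. The right side of \eqref{eq:jensen} is at least $-CKm^{-1/3}\log m$. So there is a point $q$, at distance at least $\delta$ from all the $x_j$, with $|F_i(q)|\ge1-o(1)$. By \eqref{eq:n} the same bound holds for every $F_j(q)$. Then \eqref{eq:move} gives $|u_j|\ge1-o(1)$ for all $j$, which proves the first assertion.

Now let $i$ be arbitrary. All the factors $|u_j|^2-m^{-1/3}$ in \eqref{eq:jensen} exceed $1/2$, and the left side is at most $C\omega$ by \eqref{eq:move}. Hence $\log(s/d(x_i,x_j))\le C\log m$ for all $j\ne i$. This means $d(x_i,x_j)\ge m^{-C-2}$, and it suffices to take $K=C+4$.
\end{proof}

We fix this $K$. Set $\eps=2e^{-\Psi_*/2}$ and
\[
\mathcal D=\big\{p=(x,\tau):\ \tau=\eps e^{\sigma/2}v,\ (x,v)\in\mathcal K,\ |\sigma|\le2/m\big\}.
\]
From now on $a\lesssim b$ and $a=O(b)$ mean $|a|\le Cm^Cb$, with $C$ independent of $m$ and of $p$ in a small neighbourhood of $\mathcal D$. By Lemma \ref{lem:size} and Proposition \ref{prop:sep},
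\[
\eps\lesssim|\tau_i|\lesssim\eps,\qquad\delta^{-1}\lesssim1,\qquad\log(1/\eps)\lesssim1,
\]
and $O(\eps^\theta)\to0$ as $m\to\infty$ for every $\theta>0$. Polynomial losses in $m$ are therefore harmless.

\subsection{Approximate solutions}
Given $p$, define singular solutions of $L\xi=0$, one for each sheet:
\[
\xi_0=\sum_jG(\cdot,x_j)\tau_j,\qquad\xi_\ell=-\sum_{\ell(j)=\ell}G(\cdot,x_j)\tau_j\quad(\ell\ge1).
\]
In the coordinates centred at $x_i$, for $|z|\le\delta/2$,
\begin{equation}\label{eq:xi}
\xi_0=\tau_i\log|z|+c_i^++O(\eps|z|),\qquad\xi_{\ell(i)}=-\tau_i\log|z|+c_i^-+O(\eps|z|),
\end{equation}
where $c_i^+-c_i^-=(\mathsf G\tau)_i$. This expansion and those below may be differentiated, each derivative costing a factor $|z|^{-1}$.

Put $a_i=|\tau_i|$ and $y_i=c_i^-+\tau_i\log(2/a_i)$. Let $C_i\subset T_{x_i}\Sigma\times\nu_{x_i}$ be the Euclidean catenoid
\[
(s,\theta)\mapsto(a_i\cosh s\,e^{\mathrm i\theta},\ y_i+s\tau_i).
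\]
Its upper and lower halves are the graphs of $\zeta_i^\pm=y_i\pm\tau_i\arccosh(|z|/a_i)$. Set $r=\eps^{3/4}$. For $r\le|z|\le2r$,
\begin{equation}\label{eq:mismatch}
\zeta_i^+-\xi_0=\lambda_i+O(\eps^{3/2}),\qquad\zeta_i^--\xi_{\ell(i)}=O(\eps^{3/2}),
\end{equation}
where
\begin{equation}\label{eq:lambda}
\lambda_i=\tau_i\log\frac4{a_i^2}-(\mathsf G\tau)_i=\frac12\,\partial_{\tau_i}\mathcal E=O(\eps).
\end{equation}

Let $\psi_i=\eta(|z|/r)$. The immersed surface $S_p$ consists of the following pieces:
\begin{itemize}
\item the \emph{necks} $C_i\cap\{|z|\le r\}$;
\item the graph of $\xi_0+\sum_i\psi_i(\zeta_i^+-\xi_0)$ over $\Sigma\setminus\bigcup_iB_r(x_i)$;
\item for each $\ell\ge1$, the graph of $\xi_\ell+\sum_{\ell(i)=\ell}\psi_i(\zeta_i^--\xi_\ell)$ over $\Sigma\setminus\bigcup_{\ell(i)=\ell}B_r(x_i)$.
\end{itemize}
Different pieces may cross. The surface is smooth and connected. It is oriented by giving the sheets $\ell\ge1$ the orientation opposite to that of sheet $0$. Its genus is $k\gamma+m-(k-1)=k\gamma+h$.

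Define a weight $\rho$ on $S_p$ as follows. On a neck, $\rho=|z|$. On a sheet, $\rho$ is the minimum of $\delta$ and the distance to the nearest $x_i$ whose neck is attached to that sheet. Then $\eps\lesssim\rho$ and $\int_{S_p}\rho^{-2}\lesssim1$. After rescaling by $\rho(q)^{-1}$, the intrinsic balls of radius $\rho(q)/10$ about the points $q\in S_p$ have uniformly bounded geometry. For a normal section $w$, let $\|w\|_j$ be the supremum of its $C^{j,1/2}$ norms on these balls, computed with the domain rescaled and the values unchanged. We write
\[
\|w\|=\|w\|_2,\qquad\|e\|'=\|\rho^2e\|_0 .
\]

\subsection{The modified area}\label{sec:mod}
Let $Z_i=-\Delta\psi_i$, with the Euclidean Laplacian, and let $\kappa=\int|\nabla\psi_i|^2dz$, which is an absolute constant. Then
\begin{equation}\label{eq:Z}
\int Z_i\,dz=0,\qquad\int Z_i\log|z|\,dz=-2\pi,\qquad\int Z_i\psi_i\,dz=\kappa .
\end{equation}
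Let $X$ be an immersed surface close to $S_p$. Its sheet $0$ is the graph of some section $\xi$ over the support of $Z_i$. We define
\[
\Lambda_i(X,p)=\frac1\kappa\Big(\int Z_i\,\xi\,dz+2\pi\tau_i\Big),\qquad
M_i(X,p)=\frac1{a_i}\int_{i\text{-th neck of }X}\eta\Big(\frac{|z|}{a_i}\Big)\frac z{|z|}\,dA_{\rm eucl}.
\]
The vector $\Lambda_i\in\nu_{x_i}$ measures the mismatch in height, and $M_i\in T_{x_i}\Sigma$ measures the horizontal displacement of the neck. Both depend on $p$ only through $(x_i,\tau_i)$. By \eqref{eq:xi}, \eqref{eq:mismatch}, \eqref{eq:Z} and symmetry,
\begin{equation}\label{eq:LM}
\Lambda_i(S_p,p)=\lambda_i+O(\eps^{3/2}),\qquad M_i(S_p,p)=0 .
\end{equation}
The \emph{modified area} is
\begin{equation}\label{eq:A}
\mathcal A(X,p)=\Area(X)-\frac\kappa2\sum_i|\Lambda_i(X,p)|^2+\frac12\sum_i|M_i(X,p)|^2 .
\end{equation}
It does not depend on the parametrisation of $X$. Let $\mathcal H_p(w)$ be the $L^2(S_p)$-gradient of $w\mapsto\mathcal A(\exp w,p)$ on normal sections of $S_p$.

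\begin{lemma}\label{lem:error}
We have $\|\mathcal H_p(0)\|'\lesssim\eps^{3/2}$ and
\[
\mathcal A(S_p,p)=k\Area(f)-\pi\mathcal E(p)+O(\eps^{9/4}).
\]
\end{lemma}

\begin{proof}
On a neck the Euclidean mean curvature vanishes and the second fundamental form is at most $C/\rho$. The metric differs from the Euclidean one by $O(\rho)$ and has bounded derivatives. So the mean curvature is $O(1)$, and its contribution to the norm is $O(r^2)=O(\eps^{3/2})$.

On a sheet, $S_p$ is the graph of a section $\xi$ with $|\nabla^j\xi|\lesssim\eps\rho^{-j}$ and $\rho\ge r$. The slope is small and $\mathcal A$ is independent of the parametrisation, so it is enough to estimate the gradient with respect to $\xi$. By \eqref{eq:density}, this gradient is
\[
L\xi-\sum_iZ_i\Lambda_i+O\big(\eps^2\rho^{-2}+\eps^3\rho^{-4}\big),
\]
where the sum occurs only on sheet $0$. Outside the annuli $r\le|z|\le2r$ the first two terms vanish. On these annuli they combine to $O(\eps^{3/2}r^{-2})$, by \eqref{eq:mismatch} and \eqref{eq:LM}. The same estimates hold for the rescaled derivatives, which proves the first claim.

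We now compute the area, up to errors $O(r^3+\eps^4r^{-2}+\eps^{5/2})=O(\eps^{9/4})$. The $i$-th neck has area
\[
2\pi r^2+2\pi a_i^2\log(2r/a_i)-\pi a_i^2 ,
\]
and the term $2\pi r^2$ compensates for the two removed discs. Consider the quadratic part of \eqref{eq:density}, evaluated on the sections $\xi_\ell$ and summed over the sheets. Integrating by parts and using \eqref{eq:xi}, we find that it equals
\[
-\sum_i\big(2\pi a_i^2\log r+\pi\langle\tau_i,c_i^+-c_i^-\rangle\big).
\]
By \eqref{eq:Z}, the term $\psi_i\lambda_i$ on sheet $0$ adds $-2\pi\langle\tau_i,\lambda_i\rangle+\frac\kappa2|\lambda_i|^2$. The last of these terms is cancelled in \eqref{eq:A}. Altogether $\mathcal A(S_p,p)-k\Area(f)$ equals
\[
\pi\sum_i\Big(a_i^2\log\frac4{a_i^2}-a_i^2-\langle\tau_i,(\mathsf G\tau)_i\rangle-2\langle\tau_i,\lambda_i\rangle\Big)+O(\eps^{9/4}).
\]
By \eqref{eq:lambda}, the main term is $-\pi\mathcal E$.
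\end{proof}

\subsection{Second variation of the modified area}
Let $\mathbb L=D\mathcal H_p(0)$. Its model on a neck is
\[
\mathbb L_i=L_{C_i}+dM_i^*\,dM_i ,
\]
where $L_{C_i}$ is the Jacobi operator of the complete catenoid in $\mathbb R^n$.

\begin{lemma}\label{lem:cat}
There is a linear operator which assigns to each normal section $e$ of $C_i$ with $\|e\|'<\infty$ a solution of $\mathbb L_iw=e$. The rescaled $C^{2,1/2}$ norm of $w$ near $(s,\theta)$ is at most $C(1+|s|)^3\|e\|'$.
\end{lemma}

\begin{proof}
By scaling, let $a_i=1$. Write $w=w^0\mathbf n+w^1$, where $\mathbf n=(\sech s\,e^{\mathrm i\theta},-\tanh s\,\tau_i)$ and $w^1$ takes values in $\tau_i^\perp\subset\nu_{x_i}$. The operator $\cosh^2s\,L_{C_i}$ acts as $-\partial_s^2-\partial_\theta^2-2\sech^2s$ on $w^0$, and as $-\partial_s^2-\partial_\theta^2$ on $w^1$. Since $C_i$ is minimal,
\[
dM_i(w)=\int\eta'(\cosh s)\cosh s\;w^0e^{\mathrm i\theta}\,ds\,d\theta .
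\]
For the Jacobi field $b^\perp$ induced by a horizontal translation $b\in T_{x_i}\Sigma$, this gives
\begin{equation}\label{eq:c0}
dM_i(b^\perp)=-c_0b,\qquad c_0=-\pi\int\eta'(\cosh s)\,ds>0 .
\end{equation}

On sections with zero mean in $\theta$, the operator $\cosh^2s\,\mathbb L_i:C^{2,1/2}\to C^{0,1/2}$ is a compact perturbation of the invertible operator $-\partial_s^2-\partial_\theta^2$. Let $w$ be in its kernel. Pairing the equation with the decaying fields $b^\perp$ and using \eqref{eq:c0}, we get $dM_i(w)=0$. Thus $L_{C_i}w=0$. The lowest eigenvalue of $-\partial_s^2-2\sech^2s$ is $-1$, with eigenfunction $\sech s$. So $w=b^\perp$ for some $b$, and $w=0$ by \eqref{eq:c0}. The operator is therefore invertible on these sections.

For sections independent of $\theta$ we solve the ordinary differential equations with zero Cauchy data at $s=0$. The homogeneous solutions are $\tanh s$ and $1-s\tanh s$ for $w^0$, and $1$ and $s$ for $w^1$. Variation of constants gives the bound.
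\end{proof}

\begin{proposition}\label{prop:linear}
For large $m$ the operator $\mathbb L$ is invertible, and $\|\mathbb L^{-1}e\|\lesssim\|e\|'$.
\end{proposition}

\begin{proof}
Let $r_1=\eps^{5/6}$, $r_2=\eps^{11/12}$ and $\chi_j=\eta(\rho/r_j)$, so that $\eps\ll r_2\ll r_1\ll r$. We identify nearby normal spaces by projection. On the $i$-th neck, the metric rescaled by $\rho^{-1}$ is $O(r)$-close to the Euclidean one. On $\{\rho\ge r_2\}$, the rescaled surface is $O(\eps/r_2)$-close to the zero section. Consequently, with errors measured in $\|\cdot\|'$,
\begin{align}
\mathbb Lw&=\mathbb L_iw+O(r\|w\|)&&\text{on the $i$-th neck},\label{eq:modelneck}\\
\mathbb Lw&=Lw-\frac1\kappa\sum_iZ_i\int Z_iw\,dz+O(\eps^{1/12}\|w\|)&&\text{on }\{\rho\ge r_2\}.\label{eq:modelsheet}
\end{align}
The sum in \eqref{eq:modelsheet} occurs only on sheet $0$. The terms $\Lambda_i\,d^2\Lambda_i$ are $O(\eps/r)$ and are included in the error. In this proof we regard each half-neck as a part of the adjacent sheet.

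Let $\|e\|'\le1$. We construct an approximate solution of $\mathbb Lw=e$, depending linearly on $e$.

\emph{Step 1: the necks.} By Lemma \ref{lem:cat}, solve $\mathbb L_iw_i=\chi_1e$ on $C_i$, and set
\[
w'=\sum_i\chi_1w_i,\qquad e'=e-\sum_i\mathbb L_i(\chi_1w_i).
\]
Since $|s|\lesssim1$ on the necks, $\|w'\|+\|e'\|'\lesssim1$. Moreover $e'$ is supported in $\{\rho\ge r_1\}$.

We may add to $w_i$ the Jacobi field $J_\beta$ obtained by varying $\tau_i$ in a direction $\beta\in\nu_{x_i}$ with $y_i$ fixed. Indeed $dM_i(J_\beta)=0$ by symmetry, so $\mathbb L_iJ_\beta=0$. On the upper end, $J_\beta=\beta\log|z|+\text{const}+O(|\beta|\eps/|z|)$. Adding $J_\beta$ therefore changes the integral of $\psi_ie'$ over sheet $0$ by $-2\pi\beta+O(\eps^{1/6}|\beta|)$. With a suitable $\beta=O(1)$ for each $i$, we arrange that
\begin{equation}\label{eq:noflux}
\int_{\text{sheet }0}\psi_i\,e'\,dz=0\qquad\text{for all }i .
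\end{equation}

\emph{Step 2: the sheets.} Extend the restriction of $e'$ to sheet $\ell$ by zero to all of $\Sigma$, and solve $Lu_\ell=e'$. By \eqref{eq:green}, the bound $\int\rho^{-2}\lesssim1$ and Schauder estimates, $\|u_\ell\|\lesssim1$.

If neck $i$ is attached to sheet $\ell$, then $Lu_\ell=0$ on $B_{r_1}(x_i)$. So, for $|z|\le r_1/2$,
\[
u_0=b_i^++O(|z|/r_1),\qquad u_{\ell(i)}=b_i^-+O(|z|/r_1),
\]
with constants $b_i^\pm\in\nu_{x_i}$ of size $O(1)$. Also, by \eqref{eq:noflux},
\[
\int Z_iu_0\,dz=-\int\psi_i\Delta u_0\,dz=\int\psi_ie'\,dz+O(r)=O(r).
\]
Thus the nonlocal term in \eqref{eq:modelsheet} is negligible on $u_0$.

\emph{Step 3: matching.} By \eqref{eq:Z}, the model operator in \eqref{eq:modelsheet} annihilates $\psi_ib$ on sheet $0$, for any constant $b$, up to an error $O(r|b|)$. We may therefore replace $u_0$ by $u_0+\sum_i\psi_i(b_i^--b_i^+)$. Both sheets adjacent to neck $i$ then have the value $b_i^-$ at $x_i$.

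Let $w''=u_\ell$ on the part of sheet $\ell$ where $\rho\ge2r_2$. On the rest of the $i$-th neck, let
\[
w''=\chi_2\,(b_i^-)^\perp+(1-\chi_2)u_\ell ,
\]
with $\ell=0$ on the upper half and $\ell=\ell(i)$ on the lower half. There $w''=(b_i^-)^\perp+O(r_2/r_1+\eps/r_2)$, and $\mathbb L_i(b_i^-)^\perp=0$.

By \eqref{eq:modelneck} and \eqref{eq:modelsheet}, the section $w=w'+w''$ satisfies $\|w\|\lesssim1$ and $\|\mathbb Lw-e\|'\lesssim\eps^{1/12}$. A Neumann series gives a right inverse of norm $O(1)$. Since $\mathbb L$ is a finite-rank perturbation of a self-adjoint elliptic operator, it has index zero, and so it is invertible.
\end{proof}

\subsection{Reduction to finite dimensions}\label{sec:red}

\begin{proposition}\label{prop:red}
For large $m$ there is a family of smooth immersed surfaces $X_p=\exp w_p$, with $\|w_p\|\lesssim\eps^{3/2}$, such that $\mathcal F(p)=\mathcal A(X_p,p)$ is $C^1$ near $\mathcal D$ and
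\begin{enumerate}[label=(\alph*)]
\item $\mathcal F=k\Area(f)-\pi\mathcal E+O(\eps^{9/4})$;
\item $\partial_\sigma\mathcal F=-\pi\,\partial_\sigma\mathcal E+O(\eps^{5/2})$;
\item if $d\mathcal F(p)=0$, then $X_p$ is minimal and has area $\mathcal F(p)$.
\end{enumerate}
\end{proposition}

\begin{proof}
After rescaling, all the terms of $\mathcal H_p$ are smooth functions of $w/\rho$ with bounded derivatives. Hence $D^2\mathcal H_p(w)$ has norm $O(\eps^{-1})$ on the ball $\|w\|\le\eps^{5/4}$. By Lemma \ref{lem:error} and Proposition \ref{prop:linear}, the map $w\mapsto w-\mathbb L^{-1}\mathcal H_p(w)$ is a contraction of this ball. Its unique fixed point $w_p$ satisfies $\mathcal H_p(w_p)=0$ and $\|w_p\|\lesssim\eps^{3/2}$. It is smooth by elliptic regularity, and $D\mathcal H_p(w_p)$ is invertible. Moreover
\[
|\mathcal A(X_p,p)-\mathcal A(S_p,p)|\lesssim\eps^3\int\rho^{-2}\lesssim\eps^3 ,
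\]
which proves (a).

For $p$ near a given $p_0$, write all surfaces as normal graphs over $S_{p_0}$. The implicit function theorem gives a $C^1$ family of critical points of $\mathcal A(\cdot,p)$ through $X_{p_0}$. By uniqueness of the fixed point, this family is $X_p$. So $\mathcal F$ is $C^1$. Since $X_p$ is critical and $\Area$ does not depend on $p$,
\begin{equation}\label{eq:envelope}
d\mathcal F=\sum_i\big(\langle M_i,d_pM_i\rangle-\kappa\langle\Lambda_i,d_p\Lambda_i\rangle\big),
\end{equation}
where $d_p$ is computed with the surface $X_p$ held fixed.

Derivatives in $x_i$ are taken with $\tau_i$ parallel. Moving $x_i$ with unit velocity $b$ changes the coordinates $(z,y)$ at the rate $(-b,0)+O(|z|+|y|)$. On the support of $Z_i$ the surface has slope $O(\eps/r)$. On the support of the integrand of $M_i$, it is $O(\eps^{1/2})$-close to $C_i$ after rescaling. Also, $M_i(C_i,p)$ remains zero when only $\tau_i$ is varied in $p$. Together with \eqref{eq:c0}, these facts give
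\[
\begin{pmatrix}\partial_{x_i}M_i&\partial_{\tau_i}M_i\\ \partial_{x_i}\Lambda_i&\partial_{\tau_i}\Lambda_i\end{pmatrix}
=\begin{pmatrix}c_0I+O(\eps^{1/2})&O(\eps^{1/2})\\ O(\eps^{1/4})&\frac{2\pi}\kappa I\end{pmatrix}.
\]
This matrix is invertible. By \eqref{eq:envelope}, $d\mathcal F(p)=0$ therefore forces $M_i=\Lambda_i=0$ for all $i$. In that case $\mathcal A(\cdot,p)$ and $\Area$ have the same value and the same first variation at $X_p$, which proves (c).

Finally, \eqref{eq:LM} and the bound on $w_p$ show that $\Lambda_i=\lambda_i+O(\eps^{3/2})$ and $M_i=O(\eps^{3/2})$ on $X_p$. Hence $\partial_{\tau_i}\mathcal F=-2\pi\lambda_i+O(\eps^{3/2})$. Since $\partial_\sigma=\frac12\sum_i\langle\tau_i,\partial_{\tau_i}\rangle$, (b) follows from \eqref{eq:lambda}.
\end{proof}

\subsection{The reduced area has a critical point}

\begin{proof}[Proof of Theorem \ref{thm:local}]
Put $D=\Psi_*-\Psi$, which takes values in $[0,1/m]$ on $\mathcal K$. By \eqref{eq:Psi} and the choice of $\eps$,
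\[
\mathcal E=\eps^2e^\sigma(1-\sigma+D),\qquad\partial_\sigma\mathcal E=\eps^2e^\sigma(D-\sigma).
\]
By Proposition \ref{prop:sep}, $\mathcal K$ lies in the interior of the admissible set. Hence $D=1/m$ on $\partial\mathcal K$. Let $I\subset\mathcal D$ be the segment $|\sigma|\le2/m$ over a maximum point of $\Psi$, and set
\[
\Phi=\frac{k\Area(f)-\mathcal F}{\pi\eps^2}.
\]
By Proposition \ref{prop:red}(a),(b), for large $m$,
\[
\max_I\Phi<1+\frac1{2m}<\min_{(x,v)\in\partial\mathcal K,\ |\sigma|\le2/m}\Phi,
\qquad\pm\partial_\sigma\Phi<0\ \text{ on }\{\sigma=\pm2/m\}.
\]

Suppose that $\Phi$ has no critical point in the compact set $\mathcal D$. A partition of unity then gives a smooth vector field $W$ with $d\Phi(W)<0$ on $\mathcal D$, and with $W=\pm\partial_\sigma$ near the faces $\sigma=\pm2/m$. Every trajectory starting on $I$ leaves $\mathcal D$ in finite time. It cannot reach $\partial\mathcal K$, because $\Phi$ decreases. So it leaves transversally through one of the two faces, and this face is a locally constant function of the starting point. The two endpoints of $I$ leave through different faces, a contradiction.

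Let $p\in\mathcal D$ be a critical point. By Proposition \ref{prop:red}(c), $X_p$ is a minimal immersion into $\nu$. Let $f_m$ be its composition with the normal exponential map. Its image is within $O(\eps)$ of $f(\Sigma)$, and
\[
\Area(f_m)=k\Area(f)-\pi\eps^2(1+o(1)).
\]
At the waist of the $i$-th neck, $|A|\ge1/a_i\geq1/(2\eps)$. Properties (i)--(iii) now follow from Lemma \ref{lem:size}.

To prove (iv), let $f$ be prime. There is an open set $U\subset\Sigma$ such that, in a thin tube about the zero section, no point over $U$ has the same image in $N$ as another point of the tube. Suppose that $f_m$ factors through a covering $\varpi$. The pairs $(q,q')$ with $\varpi(q)=\varpi(q')$ form a covering space of the surface. On this space the condition $X_p(q)=X_p(q')$ is open and closed, because the normal exponential map is a local diffeomorphism. It holds when $q$ lies over $U$, and therefore everywhere. So $X_p$ itself factors through $\varpi$. However, each neck is embedded near its waist and has almost vertical tangent planes there, while every other piece of $X_p$ passing nearby is a graph of small slope. Thus $\varpi$ has degree one.
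\end{proof}

By unique continuation and the Baire theorem, minimal immersions of closed surfaces with the same image have the same value of $\max|A|$. By (iii), infinitely many of the $f_m$ are therefore geometrically distinct.

\begin{proof}[Proof of Theorem \ref{thm:main}]
The sphere given by Theorem \ref{thm:quoted}(a) is prime, nondegenerate and unstable. Apply Theorem \ref{thm:local} with $\gamma=0$ and with $h$ equal to the prescribed genus.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:generic}]
The set $\mathcal U(N)$ is open by the implicit function theorem, and Theorem \ref{thm:local} applies to each of its elements.

If $n=3$, the universal cover of $N$ is $S^3$ by the Poincar\'e conjecture. By Theorem \ref{thm:quoted}(b), a generic metric lifts to a bumpy one. Projecting the sphere of Theorem \ref{thm:quoted}(a) to $N$ proves (i).

If $n\ge4$, Theorem \ref{thm:quoted}(b)--(d) show that a generic metric has an immersed minimal sphere, and that all such spheres are nondegenerate. Together with Theorem \ref{thm:quoted}(e), this proves (ii).

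For (iii), take such a generic metric $g$ and a minimal sphere $f$. Let $\chi\ge0$ be a non-zero function supported in an embedded patch of the image, extended constantly in the normal directions. Let $d$ be the distance to the patch. For $B>0$ and small $t>0$, put $\varphi=-B\chi\,d^2\eta(d/t)$. The immersion $f$ is minimal for $e^{2\varphi}g$, with Jacobi operator $L-4B\chi$. It is unstable for large $B$, and nondegenerate for $B$ outside a discrete set. For such a $B$, the metrics $e^{2\varphi}g$ lie in $\mathcal U(N)$ and converge to $g$ in $C^1$ as $t\to0$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Al} F.~J. Almgren, \emph{Some interior regularity theorems for minimal surfaces and an extension of Bernstein's theorem}, Ann. of Math. 84 (1966).
\bibitem{CS} A.~C.-P. Chu and D. Stern, \emph{Minimal surface doublings and electrostatics for Schr\"odinger operators}, preprint (2025).
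\bibitem{DK} G. Drugan and S. Kleene, \emph{Immersed self-shrinkers}, Trans. Amer. Math. Soc. 369 (2017).
\bibitem{Gi} M. Gianocca, \emph{Rigidity in the Ginzburg--Landau approximation of harmonic spheres}, arXiv:2509.02389.
\bibitem{HK} R. Haslhofer and D. Ketover, \emph{Minimal 2-spheres in 3-spheres}, Duke Math. J. 168 (2019).
\bibitem{IMN} K. Irie, F.~C. Marques and A. Neves, \emph{Density of minimal hypersurfaces for generic metrics}, Ann. of Math. 187 (2018).
\bibitem{Ka} N. Kapouleas, \emph{Minimal surfaces in the round three-sphere by doubling the equatorial two-sphere, I}, J. Differential Geom. 106 (2017).
\bibitem{KM} N. Kapouleas and P. McGrath, \emph{Generalizing the linearized doubling approach, I: General theory and new minimal surfaces and self-shrinkers}, Camb. J. Math. 11 (2023).
\bibitem{LMM} T. Lamm, A. Malchiodi and M. Micallef, \emph{Limits of $\alpha$-harmonic maps}, J. Differential Geom. 116 (2020).
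\bibitem{MM} M. Micallef and J.~D. Moore, \emph{Minimal two-spheres and the topology of manifolds with positive curvature on totally isotropic two-planes}, Ann. of Math. 127 (1988).
\bibitem{Mo} J.~D. Moore, \emph{Bumpy metrics and closed parametrized minimal surfaces in Riemannian manifolds}, Trans. Amer. Math. Soc. 358 (2006); revised version, arXiv:1012.3906.
\bibitem{MoBook} J.~D. Moore, \emph{Introduction to Global Analysis: Minimal Surfaces in Riemannian Manifolds}, Amer. Math. Soc., 2017.
\bibitem{Ra} H.-B. Rademacher, \emph{On a generic property of geodesic flows}, Math. Ann. 298 (1994).
\bibitem{RS} S. Rota Nodari and S. Serfaty, \emph{Renormalized energy equidistribution and local charge balance in 2D Coulomb systems}, Int. Math. Res. Not. (2015).
\bibitem{SU} J. Sacks and K. Uhlenbeck, \emph{The existence of minimal immersions of 2-spheres}, Ann. of Math. 113 (1981).
\bibitem{So} A. Song, \emph{Existence of infinitely many minimal hypersurfaces in closed manifolds}, Ann. of Math. 197 (2023).
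\bibitem{WZ} Z. Wang and X. Zhou, \emph{Existence of four minimal spheres in $S^3$ with a bumpy metric}, arXiv:2305.08755.
\bibitem{Wh91} B. White, \emph{The space of minimal submanifolds for varying Riemannian metrics}, Indiana Univ. Math. J. 40 (1991).
\bibitem{Wh17} B. White, \emph{On the bumpy metrics theorem for minimal submanifolds}, Amer. J. Math. 139 (2017).
\end{thebibliography}

\end{document}
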